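# Rigorous bounds on anomalous energy diffusion in deterministic two-dimensional nonlinear lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations indicate that energy spreads superdiffusively in two-dimensional (2D) momentum-conserving nonlinear lattices, but the available proofs need harmonic forces and added noise. Here we prove lower bounds on the time-averaged mean-square deviation (MSD) of energy in purely Hamiltonian FPU-β lattices with vector displacements. The bounds hold at every temperature and every strength of the nonlinearity. In the infinite 2D lattice with stretched FPU-β columns and harmonic rows, the MSD is at least of order $t\sqrt{\ln t}$. In an unstretched 2D crystal with FPU-β bonds along one axis, it is at least of order $t^{3/2}$. The Green–Kubo conductivity therefore diverges in both systems, and the logarithmic law is not universal in 2D. For the stretched isotropic FPU-β lattice we obtain $t^{4/3}W^{-2/3}$ at long times on strips of any width $W$, and $t/\sqrt{\ln t}$ for an infinite membrane. Anomalous diffusion in the isotropic lattice of infinite width remains unproved.

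## I. Introduction

When Fourier's law holds, an energy fluctuation spreads with an MSD proportional to time. Deriving this behavior, or its failure, from Newton's equations is a long-standing problem [1,2]. For momentum-conserving chains, simulations and fluctuating hydrodynamics agree that the spreading is generally faster than diffusive [2,3].

The picture in 2D is less settled. Mode-coupling theory predicts a logarithmically divergent conductivity, that is, an MSD of order $t\ln t$ [2]. Simulations have reported logarithmic divergence [4,6], power-law divergence [5,6] and convergence [7]. Wang, Liu, Luo, Xu and Li [8] measured energy correlations in vector lattices of width 1 to 1024. They concluded that the diffusion is anomalous, with fits $t^{1.51}$ for the FPU-β lattice and $t^{1.27}$ for the purely quartic one. Data from a finite time window cannot show that such growth persists.

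Rigorous work has relied on modified dynamics. Basile, Bernardin and Olla [9] proved logarithmic divergence for the 2D harmonic lattice with conservative noise, and obtained only upper bounds for anharmonic forces. Lukkarinen and Spohn [10] proved anomalous transport for the kinetic equation of the FPU-β chain. For stretched graphene, perturbation theory [11] and simulations [12] predict a divergence caused by long-lived transverse phonons. To our knowledge, anomalous energy diffusion has not been proved for any noiseless 2D nonlinear lattice with short-range forces.

This paper gives such a proof. We construct almost conserved packets of phonons and bound the MSD by their overlap with the energy current. Bounds of this kind go back to Mazur [13], and were developed for quadratic charges by Prosen [14] and Doyon [15]. Controlling a packet through the Gibbs norm of its time derivative is the method of Maiocchi, Bambusi and Carati [16] for the cold FPU chain. That weakly scattered phonons can make the conductivity diverge is an old idea [17]. Our additions are an exact torque identity, which suppresses the decay of transverse packets at any temperature, and estimates that remain uniform in a 2D lattice.

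Section II introduces the models and two lemmas. Section III states and proves the bounds. Section IV discusses what they settle and what they leave open.

## II. Models and Methods

### A. Models

Atoms of unit mass are labelled by $x\in\mathbb Z_N\times\mathbb Z_W$, and $\mathcal N=NW$. Displacements $q_x$ and momenta $p_x$ lie in $\mathbb R^n$. Rows run along $e_1$ and columns along $e_2$. We write
$$\nabla_\delta\phi_x=\phi_{x+\delta}-\phi_x,\qquad \nabla_j=\nabla_{e_j},\qquad \nabla_j^-\phi_x=\phi_x-\phi_{x-e_j}.$$
The dynamics is generated by $H=\frac12\sum_x|p_x|^2+U(q)$, without noise or thermostats. The average $\mathbb E$ is canonical at temperature $T>0$. We remove the center of mass, so that $\sum_xq_x=0$.

The **central lattice** has
$$U=\sum_x\sum_{j=1,2}\Big(\tfrac12|R_{x,j}|^2+\tfrac{\beta_j}4|R_{x,j}|^4\Big),\qquad R_{x,j}=a_j+\nabla_jq_x. \tag{1}$$
Here $\beta_j\ge0$, and the mean bond vectors $a_1,a_2\in\mathbb R^n$ are orthogonal. The FPU-β lattice of Ref. [8] is the case $n=2$, $\beta_1=\beta_2=1$, $a_1=a_2=0$. The bond force is $F_{x,j}=(1+\beta_j|R_{x,j}|^2)R_{x,j}$, and $\dot p=\sum_j\nabla_j^-F_j$.

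The mean force has the form
$$\mathbb EF_{x,j}=\tau_ja_j,\qquad \tau_j\ge1, \tag{2}$$
where we set $\tau_j=1$ if $a_j=0$. Its direction follows from the symmetry that reverses $x_j$ and reflects the component of $q$ along $a_j$. For the inequality, note that the free energy minus $\mathcal N|a_j|^2/2$ is even along the line $\mathbb Ra_j$, and convex by Prékopa's theorem that marginals of log-concave functions are log-concave [18]. Its outward derivative $\mathcal N(\tau_j-1)|a_j|^2$ is therefore nonnegative. We put $\delta F_j=F_j-\tau_ja_j$.

The **chain crystal** has $n=2$, no stretch, and
$$U=\tfrac12\sum_{x,\delta}\nabla_\delta q_x\cdot K_\delta\nabla_\delta q_x+\tfrac\beta4\sum_x\big(\nabla_2q_x^{(2)}\big)^4. \tag{3}$$
The sum runs over $\delta\in\{e_1,e_2,e_1+e_2,e_1-e_2\}$, with
$$K_{e_j}=\mathbb 1+\gamma e_je_j^{\mathsf T},\qquad K_{e_1\pm e_2}=\tfrac\gamma2(e_1\pm e_2)(e_1\pm e_2)^{\mathsf T},\qquad \gamma>0,\ \beta\ge0.$$
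It consists of FPU-β chains along $e_2$, joined by first- and second-neighbor springs. The diagonal springs mix the two polarizations.

### B. Methods

We share the energy of each bond equally between its ends, and let $H_i$ be the energy of column $i$. In model (1) we first subtract $\tau_ja_j\cdot\nabla_jq$ from each bond energy. This removes the work of the mean tension. It changes neither $H$ nor the motion, and it leaves $H_i$ unchanged when $a_1=0$.

Then $\dot H_i=\sum_{x:\,x_1=i}(j_{x-e_1}-j_x)$. The currents in the two models are, respectively,
$$j_x=-\tfrac12(p_x+p_{x+e_1})\cdot\delta F_{x,1},\qquad j_x=-\tfrac12\sum_{\delta:\,\delta_1=1}(p_x+p_{x+\delta})\cdot K_\delta\nabla_\delta q_x.$$

Let $\rho(i,t)=\mathrm{Cov}(H_i(t),H_0(0))/W$. We define the MSD and its time average by
$$M(t)=\sum_i\frac{\sin^2(\pi i/N)}{\sin^2(\pi/N)}\,[\rho(i,t)-\rho(i,0)],\qquad \overline M(t)=\frac1t\int_0^tM(s)\,ds.$$
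Up to normalization and the initial value, $M$ is the canonical version of the MSD of Ref. [8]. The weight is the periodic form of $i^2$.

Put $\theta=2\pi/N$, $\chi_x=e^{i\theta x_1}$ and $J=\sum_x\chi_xj_x$. We use the Hermitian product $\langle O,O'\rangle=\mathrm{Cov}(O,O')/\mathcal N$ and its seminorm $\|\cdot\|$.

The mode $E=\sum_le^{i\theta l}H_l$ satisfies $\dot E=(e^{i\theta}-1)J$. Since $\sum_i\rho(i,t)$ is constant, $\|E(t)-E(0)\|^2=4\sin^2(\theta/2)M(t)$. Hence
$$M(t)=\Big\|\int_0^tJ(s)\,ds\Big\|^2=2\int_0^t(t-s)\,\mathrm{Re}\langle J(s),J\rangle\,ds. \tag{4}$$
This is the relation of Ref. [19], which thus holds for any width. The quantity $M(t)/(2T^2t)$ is the finite-time Green–Kubo conductivity.

**Lemma 1.** For every polynomial observable $Q$,
$$\overline M(t)\ge\frac{t^2|\langle J,Q\rangle|^2}{(2\|Q\|+t\|\dot Q\|)^2}.$$

*Proof.* Let $Y(s)=\int_0^sJ$. By stationarity, $\frac d{ds}\langle J(s),Q\rangle=-\langle J(s),\dot Q\rangle$. Integrating twice gives
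$$t\langle J,Q\rangle=\langle Y(t),Q\rangle+\int_0^t\langle Y(s),\dot Q\rangle\,ds.$$
By (4), the mean of $\|Y(s)\|$ over $[0,t]$ is at most $\overline M(t)^{1/2}$. Averaging the inequality $\|Y(t)\|\le\|Y(s)\|+\|Y(t-s)\|$ over $s$ gives $\|Y(t)\|\le2\overline M(t)^{1/2}$. The Cauchy–Schwarz inequality completes the proof. ∎

Only static averages remain to be estimated. Below, $c$, $C$ and the constants in $\lesssim$ and $\asymp$ depend only on $T$ and the parameters of the Hamiltonian. For a translation-covariant field $\phi$, let
$$\hat\phi(k)=\mathcal N^{-1/2}\sum_xe^{-ik\cdot x}\phi_x,\qquad S_\phi(k)=\mathbb E|\hat\phi(k)|^2.$$
The symbol of the lattice Laplacian $-\Delta$ is $\omega^2(k)=4\sum_j\sin^2(k_j/2)$, with $k\in(-\pi,\pi]^2$.

In both models $\mathrm{Hess}\,U\ge-\Delta$. In the variables $y=(p,(-\Delta)^{1/2}q)$, the Hessian of $H/T$ is therefore at least $1/T$. The Brascamp–Lieb inequalities [20, Theorems 4.1 and 5.1] then give
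$$\mathrm{Var}\,O\le T\,\mathbb E|\nabla_yO|^2. \tag{5}$$
They also bound the centered absolute moments of any linear function of $y$ by those under a Gaussian measure of covariance $T$.

A *linear field* $\xi$ is given by $\hat\xi(k)=\tilde\xi(k)\hat y(k)$. We call $\tilde\xi$ its symbol and put $[\xi]^2=\mathcal N^{-1}\sum_k|\tilde\xi(k)|^2$. It is centered, and $\mathbb E|\xi_x|^r\le C_r[\xi]^r$ for $r\ge1$.

A *local field* $\Phi_x$ is a fixed polynomial in the variables $p$ and $\nabla_jq$ near $x$, minus its mean. Its moments and those of its derivatives are bounded uniformly in $N$ and $W$.

**Lemma 2.** Let $\xi,\eta$ be linear fields and $\Phi$ a local field.

(a) $S_\Phi(k)\le C$. For any translation-covariant field $Z$,
$$|\mathbb E\,\xi_xZ_x|\lesssim\mathcal N^{-1}\sum_k|\tilde\xi(k)|\,S_Z(k)^{1/2}.$$

(b) $\mathrm{Var}\,\widehat{\eta\Phi}(k)\lesssim[\eta]^2$ for all $k$. In particular $S_{\eta\Phi}(k)\lesssim[\eta]^2$ for $k\ne0$, and $\|\sum\chi\eta\Phi\|\lesssim[\eta]$.

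(c) Suppose that $\tilde\xi(-\theta e_1)=0$ and that $\tilde\xi$ is supported on a fraction $\mu$ of the wave vectors. Then
$$\Big\|\sum\chi\,\xi\eta\Phi\Big\|^2\lesssim[\xi]^2\big([\eta]^2+\mu|\tilde\eta(-\theta e_1)|^2\big).$$

(d) Let $O=\sum_k\hat y(-k-\theta e_1)^{\mathsf T}b_\theta(k)\hat y(k)$, where $b_\theta(k)$ is Lipschitz in $(\theta,k_1)$ and $b_0(-k)^{\mathsf T}=-b_0(k)$. Then $\|O\|=O(\theta)$.

(e) Each component $q^\alpha$ of $q$ satisfies $S_{q^\alpha}(k)\ge c/\omega^2(k)$ for $k\ne0$.

*Proof.* The map $y\mapsto(p,\nabla_1q,\nabla_2q)$ has norm one. For weights $w_x$ held fixed, we therefore have
$$\Big|\nabla_y\sum_xw_x\Phi_x\Big|^2\lesssim\sum_x|w_x|^2|\Phi'_x|^2, \tag{6}$$
where $\Phi_x'$ is the vector of partial derivatives of the polynomial.

(a) The first bound follows from (5) and (6). The second follows from Parseval's identity, Cauchy–Schwarz and $S_y\le C$.

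(b) Apply (5). The derivative of $\Phi$ contributes at most $C[\eta]^2$, by (6) and Hölder's inequality. The derivative of $\eta$ contributes at most $C\mathcal N^{-1}\sum_l|\tilde\eta(l)|^2S_\Phi(k-l)\lesssim[\eta]^2$.

(c) Apply (5) and divide by $\mathcal N$. The derivative of $\Phi$ contributes at most $C[\xi]^2[\eta]^2$, as before. The derivative of $\xi$ contributes at most
$$C\mathcal N^{-1}\sum_l|\tilde\xi(l)|^2S_{\eta\Phi}(-l-\theta e_1)\lesssim[\xi]^2[\eta]^2.$$
Here we used (b) and the fact that the term $l=-\theta e_1$ is absent. The derivative of $\eta$ is treated in the same way, but that term is now present. It adds $C|\tilde\eta(-\theta e_1)|^2|\mathbb E\xi_x\Phi_x|^2$. By (a) and Cauchy–Schwarz, $|\mathbb E\xi_x\Phi_x|^2\lesssim\mu[\xi]^2$.

(d) The substitution $k\to-k-\theta e_1$ replaces $b_\theta(k)$ by $\frac12[b_\theta(k)+b_\theta(-k-\theta e_1)^{\mathsf T}]=O(\theta)$. Now use (5).

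(e) Integration by parts in the Gibbs measure gives $\mathbb E[\hat q^\alpha(k)^*\,\hat{\dot p}^\alpha(k)]=-T$. The force is a sum of lattice differences of local fields, so $S_{\dot p^\alpha}\lesssim\omega^2$ by (a). Apply Cauchy–Schwarz. ∎

We write $O\simeq O'$ when $\|O-O'\|=O(\theta)$. The constant here may depend on $t$, and on $W$ when the width is fixed. Such errors vanish because $N\to\infty$ first.

## III. Results and Discussions

### A. Lower bounds on the MSD

In the theorems, $\overline M(t)$ stands for its lower limit as $N,W\to\infty$ at fixed $t$. The exception is Theorem 1(b), where $W$ is fixed and $N\to\infty$. The constants $c>0$ and $t_0$ depend only on $T$ and the parameters of the Hamiltonian.

**Theorem 1 (central lattice).** For every $T>0$ and all $t\ge t_0$, the following hold.

(a) *Infinite lattice with harmonic rows.* If $n\ge2$, $a_1=0$, $a_2\ne0$, $\beta_1=0$ and $\beta_2$ is arbitrary, then
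$$\overline M(t)\ge c\,t\sqrt{\ln t}.$$

(b) *Strips.* If $n\ge2$, $a_1\neq0$, $a_2=0$ and $\beta_1,\beta_2$ are arbitrary, then for every width $W\le t$,
$$\overline M(t)\ge c\min\Big\{\frac{t^{4/3}}{W^{2/3}},\ \frac{t^{3/2}}{W(\ln2W)^{1/4}}\Big\}.$$

(c) *Infinite membrane.* If $n\ge3$, $a_1,a_2\ne0$ and $\beta_1,\beta_2$ are arbitrary, then
$$\overline M(t)\ge c\,t/\sqrt{\ln t}.$$

**Theorem 2 (chain crystal).** For every $T>0$, $\gamma>0$, $\beta\ge0$ and all $t\ge t_0$,
$$\overline M(t)\ge c\,t^{3/2}.$$

By (4), Theorems 1(a) and 2 show that the Green–Kubo conductivity is unbounded in an infinite 2D lattice. In these two models the modes with $k_2=0$ are exactly harmonic. They form a fraction $1/W$ of all modes and drop out as $W\to\infty$. The bounds come from modes that do feel the nonlinearity.

### B. Torque balance and an almost conserved packet

Let $I=\{i:a_i\ne0\}$, and let $\zeta$ be a unit vector orthogonal to $a_1$ and $a_2$. For $v,w\in\mathbb R^n$ and $i\in I$, define
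$$v^z=\zeta\cdot v,\qquad v^i=a_i\cdot v/|a_i|^2,\qquad \{v,w\}_i=v^zw^i-v^iw^z.$$
The transverse displacement is $z=q^z$.

Fix a cutoff $K>0$. Split $q=q^<+q^>$ and $p=p^<+p^>$ into Fourier modes with $|k|\le K$ and $|k|>K$. Let
$$\nu=\mathcal N^{-1}\#\{k:|k|\le K\},\qquad \Lambda=\mathcal N^{-1}\sum_{|k|>K}\omega^{-2}(k).$$

**Lemma 3.** For $i\in I$, the transverse force satisfies the exact identity
$$F_i^z=\tau_i\nabla_iz+\ell_i-\dot s_i+\sum_j\nabla_j^-m_{ij}, \tag{7}$$
where
$$s_i=\{q^>,p\}_i,\qquad (m_{ij})_x=\{q^>_{x+e_j},\delta F_{x,j}\}_i,\qquad \ell_i=\sum_j\{\nabla_jq^<,\delta F_j\}_i-\{p^<,p\}_i.$$

*Proof.* A central force exerts no torque about its bond, so
$$0=\{R_j,F_j\}_i=\{\nabla_jq,F_j\}_i-\delta_{ij}F_j^z.$$
Summing over $j$ and using (2) gives
$$F_i^z=\tau_i\nabla_iz+\sum_j\{\nabla_jq,\delta F_j\}_i.$$
The discrete product rule gives
$$\sum_j\nabla_j^-m_{ij}=\sum_j\{\nabla_jq^>,\delta F_j\}_i+\{q^>,\dot p\}_i.$$
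Finally, $\{p,p\}_i=0$ implies $\dot s_i=\{q^>,\dot p\}_i-\{p^<,p\}_i$. The three equations together yield (7). ∎

The nonlinear part of the transverse force is thus a total derivative, up to the small remainder $\ell_i$. Each of $\ell_i,s_i,m_{ij}$ is a finite sum of products $\eta\Phi$. For $\ell_i$ we have $[\eta]^2\lesssim\nu$ and $|\tilde\eta|\lesssim1$. For $s_i$ and $m_{ij}$ we have $[\eta]^2\lesssim\Lambda$, and $\tilde\eta$ vanishes for $|k|\le K$.

Choose a real function $g(k)$ with the following properties:

- It is odd and Lipschitz in $k_1$, with $|g|\le1$ and $k_1g(k)\ge0$.
- It vanishes near $k=0$ and is supported in $|k_2|\le|k_1|\le1$.
- In case (b) of Theorem 1, it vanishes unless $k_2=0$.

Let $\mu$ be the fraction of wave vectors in its support, and put $G=\mathcal N^{-1}\sum_k|g(k)|$. Define the real linear field $f$ by $\hat f=i\omega g\,\hat z$, and set
$$Q=\sum_x\chi_x\Big[f_xp_x^z-\sum_{i\in I}(\nabla_if)_x(s_i)_x\Big]. \tag{8}$$
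The first term compares the energies of right- and left-moving transverse waves. The second will cancel the term $\dot s_i$ in (7).

**Proposition.** Put $k_I^2=\sum_{i\in I}k_i^2$. There is a constant $\varepsilon>0$ with the following property. Suppose that $G$ is bounded away from zero as $N\to\infty$, and that on the support of $g$
$$\nu+|k|^2\Lambda\le\varepsilon,\qquad t^2k_I^2\big(\nu+\mu+|k|^2\Lambda\big)\le B. \tag{9}$$
Then $\overline M(t)\ge c_B\,t^2G$ for all sufficiently large $N$.

*Proof.* We estimate the three quantities in Lemma 1.

*Norm.* The symbols of $f$ and $\nabla_if$ are bounded by $|g|$ and $|k_i||g|$. Lemma 2(b,c) and (9) give $\|Q\|^2\lesssim G$.

*Time derivative.* The field $\dot f$ has Fourier transform $i\omega g\,\hat p^z$. Since $g$ is odd, Lemma 2(d) gives
$$\sum\chi\dot fp^z\simeq0,\qquad \sum\chi\,\nabla_jf\,\nabla_jz\simeq0.$$
In a summation by parts, a difference that falls on $\chi$ costs $O(\theta)$, by Lemma 2(b,c). Hence
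$$\frac d{dt}\sum\chi fp^z\simeq-\sum_j\sum\chi\,(\nabla_jf)F_j^z.$$
A direction $j\notin I$ contributes nothing. Indeed $F_1^z=\nabla_1z$ in case (a), and $\nabla_2f=0$ in case (b).

For $i\in I$ we insert (7). The terms containing $\dot s_i$ cancel against the derivative of the second part of (8). What remains is
$$\dot Q\simeq\sum_{i\in I}\sum\chi\Big[-(\nabla_if)\,\ell_i-(\nabla_i\dot f)\,s_i+\sum_j(\nabla_j\nabla_if)\,m_{ij}\Big].$$
The symbols of $\nabla_i\dot f$ and $\nabla_j\nabla_if$ are bounded by $|k_i||k||g|$. Lemma 2(c) and (9) now give
$$\|\dot Q\|^2\lesssim\mathcal N^{-1}\sum_kg^2k_I^2\big(\nu+\mu+|k|^2\Lambda\big)+O(\theta^2)\le BG/t^2+O(\theta^2).$$

*Overlap.* Both $J$ and $Q$ are linear in the momenta, which are independent Gaussians. With $\bar f_x=(f_x+f_{x+e_1})/2$, averaging over the momenta gives
$$\langle J,Q\rangle=-T\,\mathbb E[\bar f_xF^z_{x,1}]+\frac T2\sum_{i\in I}\mathbb E\big[(\nabla_if)_x\{q_x^>,\delta F_{x,1}+\delta F_{x-e_1,1}\}_i\big]+O(\theta).$$
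By Lemma 2(a,b), the sum over $i$ is bounded by $C\mathcal N^{-1}\sum|g||k|\sqrt\Lambda\le C\sqrt\varepsilon\,G$.

In case (a), $F_1^z=\tau_1\nabla_1z$. In the other cases we use (7) and stationarity, which give
$$\mathbb E[\bar f(F_1^z-\tau_1\nabla_1z)]=\mathbb E[\bar f\ell_1]+\mathbb E[\dot{\bar f}s_1]-\sum_j\mathbb E[(\nabla_j\bar f)m_{1j}].$$
By Lemma 2(a,b), this is bounded by $C\mathcal N^{-1}\sum|g|(\sqrt\nu+|k|\sqrt\Lambda)\le C\sqrt\varepsilon\,G$.

For the main term, Lemma 2(e) and $|k_2|\le|k_1|\le1$ give
$$\mathbb E[\bar f\,\nabla_1z]=\mathcal N^{-1}\sum_k\omega\,g\sin k_1\,S_z(k)\ge cG.$$
Since $\tau_1\ge1$, we obtain $|\langle J,Q\rangle|\ge cG-O(\theta)$ when $\varepsilon$ is small enough. Lemma 1 completes the proof. ∎

### C. Energy diffusion in the central lattice

We now prove Theorem 1. In each case we choose a set $\Omega$, and take $g$ supported in $\Omega$ with $|g|=1$ on at least half of it. Then $G\asymp\mu$.

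*Case (a).* Here $k_I=|k_2|$. Take $K=t^{-1/3}$ and
$$\Omega=\Big\{t^{-1/3}\le|k_1|\le t^{-1/6},\ \ |k_1k_2|\le\frac1{t\sqrt{\ln t}}\Big\}.$$
As $N,W\to\infty$, we have $\nu\lesssim t^{-2/3}$ and $\Lambda\lesssim\ln t$. The area under the hyperbola gives
$$\mu\asymp\frac1{t\sqrt{\ln t}}\int_{t^{-1/3}}^{t^{-1/6}}\frac{dk_1}{k_1}\asymp\frac{\sqrt{\ln t}}t.$$
On $\Omega$ we have $|k_2|\le|k_1|$ and
$$\nu+\mu+|k|^2\Lambda\lesssim k_1^2\ln t\le t^{-1/3}\ln t.$$
Both conditions in (9) therefore hold for large $t$, and $\overline M(t)\gtrsim t^2\mu\asymp t\sqrt{\ln t}$.

*Case (b).* Take $\Omega=\{K/2\le|k_1|\le K,\ k_2=0\}$. As $N\to\infty$,
$$\mu\asymp\frac KW,\qquad \nu\lesssim\frac KW+K^2,\qquad \Lambda\lesssim\frac1{KW}+\ln2W.$$
In the bound on $\Lambda$, the line $k_2=0$ gives the first term. Each line $k_2=2\pi l/W\ne0$ gives at most $C/|l|$.

The second condition in (9) follows from $t^2K^2(K/W+K^2\ln2W)\lesssim1$. This holds for
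$$K=\min\big\{(W/t^2)^{1/3},\ (t^2\ln2W)^{-1/4}\big\}.$$
The first condition then holds for large $t$, uniformly in $W\le t$. Thus $\overline M(t)\gtrsim t^2K/W$, which is the stated bound.

*Case (c).* Take $K=(t\sqrt{\ln t})^{-1/2}$ and $\Omega=\{K/2\le|k_1|\le K,\ |k_2|\le K/2\}$. Then $\mu\asymp\nu\asymp K^2$ and $\Lambda\lesssim\ln t$, so (9) holds for large $t$. Hence $\overline M(t)\gtrsim t^2K^2=t/\sqrt{\ln t}$. ∎

In case (a), each octave of wavelengths adds $1/\sqrt{\ln t}$ to the bound on the conductivity, and there are about $\ln t$ octaves. The row bonds need only be harmonic in the plane spanned by $a_2$ and $\zeta$. For $n\ge3$ one may add to each of them a term $\beta'(e\cdot R_{x,1})^4/4$, with $\beta'>0$ and $e$ orthogonal to that plane. The identities $\{R_1,F_1\}_2=0$ and $F_1^z=\nabla_1z$ survive, as do the symmetries and convexity. The proof is unchanged, and every bond is then anharmonic.

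Case (b) covers the FPU-β Hamiltonian of Ref. [8] under an arbitrarily small stretch. Diffusion is anomalous at every fixed width, and also along any sequence of widths $W\le t^{1/2-\epsilon}$ with $\epsilon>0$.

### D. Power-law diffusion in the chain crystal

We now prove Theorem 2. The harmonic part of (3) has the real, even, symmetric dynamical matrix
$$D(k)=\sum_\delta2(1-\cos k\cdot\delta)K_\delta.$$
On the axis $k_2=0$,
$$D(k_1,0)=(1-\cos k_1)\,\mathrm{diag}(2+4\gamma,\ 2+2\gamma).$$
For $1\le|k_1|\le2$ and small $k_2$, the upper eigenvalue is therefore simple. Its projector $\Pi(k)$ is smooth and even, and
$$\Pi(k)=e_1e_1^{\mathsf T}+O(k_2). \tag{10}$$

Let $g$ be odd and Lipschitz, with $|g|\le1$ and $k_1g\ge0$. Let it be supported in $\{1\le|k_1|\le2,\ |k_2|\le t^{-1/2}\}$, with $|g|=1$ on half of this set. Then $G=\mathcal N^{-1}\sum|g|\asymp t^{-1/2}$. Define
$$\hat f=ig\,\Pi\,\hat q,\qquad Q=\sum_x\chi_x\,f_x\cdot p_x.$$
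Lemma 2(b) gives $\|Q\|^2\lesssim G$.

*Time derivative.* The matrices $g\Pi$ and $gD\Pi$ are symmetric and odd in $k$. By Lemma 2(d), the kinetic and harmonic terms of $\dot Q$ are $\simeq0$. Therefore
$$\dot Q\simeq-\beta\sum\chi\,\big(\nabla_2f^{(2)}\big)\big(\nabla_2q^{(2)}\big)^3.$$
The cube is centered by the symmetry $q\to-q$, so it is a local field. The symbol of $\nabla_2f^{(2)}$ is at most $Ck_2^2|g|$. One factor $k_2$ comes from the difference, and the other from (10). Lemma 2(b) gives
$$\|\dot Q\|^2\lesssim G/t^2+O(\theta^2).$$

*Overlap.* Collecting the coefficient of $p_x$ in the current gives $J\simeq\sum\chi\,p\cdot Z$, with $\hat Z=-\frac i2(\partial_{k_1}D)\hat q$. Hence
$$\langle J,Q\rangle=-\frac T{2\mathcal N}\sum_kg(k)\,\mathbb E\big[\hat q^\dagger(\partial_{k_1}D)\,\Pi\,\hat q\big]+O(\theta).$$
By (10),
$$(\partial_{k_1}D)\Pi=(2+4\gamma)\sin k_1\,e_1e_1^{\mathsf T}+O(k_2).$$
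On the support of $g$ we have $S_q\le C$ by (5), $S_{q^{(1)}}\ge c$ by Lemma 2(e), and $|\sin k_1|\ge\sin1$. Thus $|\langle J,Q\rangle|\ge cG-O(\theta)$ for large $t$.

Lemma 1 now gives $\overline M(t)\gtrsim t^2G\asymp t^{3/2}$. ∎

The carriers here are longitudinal phonons that cross the chains almost at right angles. They stretch the nonlinear bonds only at second order in the angle. The quartic term can therefore be replaced by any convex polynomial of the same bond variable. Its derivative only needs to be centered, which does not change the force.

## IV. Conclusions and discussion

We have proved that energy diffusion is anomalous in two families of infinite 2D momentum-conserving FPU-β lattices. The dynamics is Newton's, the temperature and nonlinearity are arbitrary, and no ergodic, kinetic or mode-coupling assumption enters. For these families, the anomaly that Ref. [8] inferred from simulations becomes a theorem valid at all large times. Theorem 2 also shows that the logarithmic law cannot hold for all 2D momentum-conserving nonlinear lattices with short-range forces.

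The results have definite limits. They are lower bounds on a time average, and we do not claim that their exponents are sharp. Both infinite lattices with proved anomalous diffusion are anisotropic. The exponent $3/2$ of Theorem 2 therefore does not confirm the fitted value $1.51$ of Ref. [8], which concerns another lattice. The purely quartic lattice is not covered, because it lacks the uniform convexity behind (5). For the isotropic FPU-β lattice we need a stretch. We then obtain superdiffusion on every strip, but only the bound $t/\sqrt{\ln t}$ at infinite width.

That last case is marginal for the method. The torque identity guarantees a lifetime of order $|k|^{-2}$, up to a logarithm, while a fraction of order $|k|^2$ of the modes have wave number below $|k|$. A packet of the same size and overlap with a lifetime $|k|^{-2-\epsilon}$ would give a power law for the isotropic membrane, in line with the divergence predicted in Refs. [11,12]. Constructing one appears to require dynamical information beyond the equilibrium estimates used here.
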